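# How large must a semidefinite relaxation be? The accuracy exponent of polynomial optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Scheiderer showed that some convex semialgebraic sets have no exact semidefinite representation. We show that some have no efficient approximate representation either. Consider semidefinite programs that minimize all quartics on $[-1,1]^n$ to relative accuracy $\varepsilon$. As $\varepsilon\to0$, every such program has $\Omega(\varepsilon^{-n/4+O(\sqrt n)})$ matrix entries, and $O(\varepsilon^{-n/4})$ entries suffice. For separable states on $\mathbb C^D\otimes\mathbb C^D$, the optimal size is $\varepsilon^{-\Theta(D)}$ once $\varepsilon$ is below a fixed inverse power of $D$. The lower bound for separable states uses the extremal Chebyshev example of Henrion and Safey El Din.

## 1. Introduction

### The problem

A *spectrahedral shadow of size $N$* is an affine image of a set
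$$\{w\in\mathbb R^p: A_1(w)\succeq0,\dots,A_b(w)\succeq0\},\qquad N=\sum_{i=1}^b R_i^2\ge1,$$
where $A_i$ is an affine map into the real symmetric $R_i\times R_i$ matrices. Thus $N$ counts matrix entries. Linear equations are free, and coefficients are arbitrary reals.

Nemirovski asked whether every convex semialgebraic set is a spectrahedral shadow, and Helton and Nie [HN] conjectured that it is. Scheiderer [S] disproved this. The approximate question remained: can every compact convex semialgebraic set be approximated within $\varepsilon$ by a shadow of size $\operatorname{polylog}(1/\varepsilon)$, or at least $\varepsilon^{-o(1)}$? If not, what size is needed?

The central case is polynomial optimization. Write $\|f\|=\max_{[-1,1]^n}|f|$. An *$\varepsilon$-relaxation* in degree $d$ is a spectrahedral shadow $\mathcal C$ of linear functionals $L$ on $\mathbb R[x_1,\dots,x_n]_{\le d}$, all with $L(1)=1$, such that:

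- $\mathcal C$ contains the evaluation at every point of $[-1,1]^n$;
- $L(f)\ge\min_{[-1,1]^n}f-\varepsilon\|f\|$ for all $L\in\mathcal C$ and all $f$.

Let $N_{n,d}(\varepsilon)$ be the least size of an $\varepsilon$-relaxation. Throughout, $0<\varepsilon\le1$.

### Previous results

*Fast approximations.* Euclidean balls have polyhedral approximations of size logarithmic in $1/\varepsilon$ [BN]. The matrix logarithm has comparably small semidefinite approximations [FSP].

*The moment-SOS hierarchy.* Henrion and Safey El Din [HS] found its sharp convergence rate in one variable. Sharp rates in all dimensions have since been given in [B+] and [ZG]. On the cube, the worst-case error at level $r$ is $\Theta(r^{-4})$ for $n\ge2$ and $d\ge4$ [B+]. The hierarchy therefore has size $\Theta(\varepsilon^{-n/2})$. These lower bounds concern this one hierarchy.

*Arbitrary programs.* The nonexistence theorems of Scheiderer [S] and, for separable states, of Fawzi [F] give no rate. Lee, Raghavendra and Steurer [LRS] proved size lower bounds for Boolean problems. Exponential bounds are now known for matching [O] and constraint satisfaction [KL]. For separable states, bounds superpolynomial in the dimension are due to Harrow, Natarajan and Wu [HNW] and to Gharibian, Hecht and Rudolph [GHR].

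A bound obtained from a problem on $n$ bits cannot exceed $2^{O(n)}$, however small $\varepsilon$ is. To my knowledge, no bound $\varepsilon^{-c}$ with $c>0$ was known for any fixed convex semialgebraic set.

### New results

**Theorem 1 (the exponent).** For $n\ge1$ and $d\ge4$ there are $c,C>0$, depending only on $n$ and $d$, such that
$$c\,(1/\varepsilon)^{\,n/4-4\sqrt n-18}\ \le\ N_{n,d}(\varepsilon)\ \le\ C\,(1/\varepsilon)^{\,n/4}.$$

**Theorem 2 (a bound uniform in $n$).** There is an absolute constant $A$ such that, for $n\ge45$ and $d\ge4$,
$$N_{n,d}(\varepsilon)\ge (n^A\varepsilon)^{-\lfloor (n-33)/12\rfloor}.$$
Moreover, $N_{n,4}(\varepsilon)=\varepsilon^{-\Theta(n)}$ uniformly for $n\ge45$ and $\varepsilon\le n^{-2A}$.

Let $\mathrm{Sep}_D=\operatorname{conv}\{xx^*\otimes yy^*: x,y\in\mathbb C^D,\ |x|=|y|=1\}$.

**Theorem 3 (separable states).** There is an absolute constant $A'$ such that the following holds uniformly for $D\ge46$ and $\varepsilon\le D^{-A'}$. The least size of a spectrahedral shadow that contains $\mathrm{Sep}_D$ and lies within trace-norm distance $\varepsilon$ of it is $\varepsilon^{-\Theta(D)}$.

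In particular, the approximate Helton–Nie question has a negative answer. Every shadow within Hausdorff distance $\varepsilon$ of
$$\operatorname{conv}\{(x^\alpha)_{1\le|\alpha|\le4}:x\in[-1,1]^{45}\}$$
has size $\Omega(1/\varepsilon)$, because adding a small box turns it into an $O(\varepsilon)$-relaxation. Theorem 1 also shows that, for large $n$, the size of the moment-SOS hierarchy is about the square of the optimal size.

### Method and credit

Our univariate step resembles the way the authors of [HS] produce a certificate where no exact one exists. They add a small correction to obtain a nonnegative *univariate* polynomial, write that polynomial as a sum of squares of controlled degree, and substitute. We correct and factor Radon transforms of the matrices of an arbitrary semidefinite program, one variable at a time, with a Taylor remainder as the correction. This turns a small program into a low-degree sum of squares.

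We take from [HS] their Chebyshev analysis of the cost of recovering $t$ from $t^3(1-t)$. The cost is only polynomially small in the degree, and this supplies the hard instances for Theorems 2 and 3.

Composing a hard instance with a gadget and averaging is the strategy of [LRS]. Real inner products as low-rank gadgets with strong cancellation appear in [HHL]. I have not compared the coordinatewise factorization below with the proofs in [O, KL], and I claim no priority for that device in the discrete setting.

## 2. Conventions and quoted facts

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|_F$ for the Frobenius norm. The Schatten 4-norm is $\|B\|_{S_4}=\|BB^T\|_F^{1/2}$. For a matrix function on a probability space, $\|Q\|_2^2=\mathbb E\|Q\|_F^2$. We often use that $0\preceq X\preceq Y$ implies $\|X\|_F\le\|Y\|_F$.

A *quartic* is a polynomial of degree at most four. We write $|f|_1$ for the sum of the absolute values of the coefficients of $f$.

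Let $\mathcal C$ be a shadow of functionals on quartics, all with $L(1)=1$. Call it *$\varepsilon$-sound* if it contains all evaluations on $[-1,1]^n$ and
$$L(f)\ge-\varepsilon|f|_1\quad\text{for all }L\in\mathcal C\text{ and all quartics }f\text{ nonnegative on }\mathbb R^n.$$
Since $\|f\|\le|f|_1$, an $\varepsilon$-relaxation in degree $d\ge4$ restricts to an $\varepsilon$-sound shadow of the same size. We prove the lower bounds of Theorems 1 and 2 for all $\varepsilon$-sound shadows.

Besides textbook results, we use the following four facts.

**(F1) Markov's inequality.** A polynomial $p$ of degree at most $r$ with values in a normed space satisfies $\max_{[-1,1]}\|p'\|\le r^2\max_{[-1,1]}\|p\|$.

**(F2) Markov–Lukács.** A polynomial of degree at most $2r$ that is nonnegative on $[0,1]$ equals $\sigma_0+\sigma_1t(1-t)$. Here $\sigma_0,\sigma_1$ are sums of squares of degrees at most $2r$ and $2r-2$.

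**(F3) The matrix version on the line** [CLR]. Let $\Pi(t)$ be a real symmetric matrix polynomial of degree at most $2s$ with $\Pi(t)\succeq0$ for all real $t$. Then $\Pi=BB^T$ for a rectangular real matrix polynomial $B$ of degree at most $s$.

**(F4) The Chebyshev example** [HS, Theorem 2 and §5.1]. For $r\ge2$, let $\mathcal M_r$ be the cone of polynomials $\sigma_0+\sigma_1t^3(1-t)$, where $\sigma_0,\sigma_1$ are sums of squares of degrees at most $2r$ and $2r-4$. Then $t+c\in\mathcal M_r$ if and only if $c\ge 1/(4r(r-1))$.

## 3. From an arbitrary program to a sum of squares

### 3.1 A normalized factorization

The first lemma combines the factorization theorem of [GPT] with an $L^2$ version of the rescaling in [BDP].

**Lemma 4.** Let $\mathcal C$ be a shadow of size $N$ containing the evaluations on $[-1,1]^n$. Let $\mathcal A$ and $\mathcal X\subseteq[-1,1]^n$ be semialgebraic sets with Borel probability measures. Let $(g_a)_{a\in\mathcal A}$ be a semialgebraic family of polynomials with $L(g_a)\ge0$ for all $L\in\mathcal C$, and with $g_a\le G$ on $\mathcal X$, where $G>0$. Then there are bounded Borel matrix functions $P,Q\succeq0$ such that
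$$g_a(x)=\operatorname{tr}P(a)Q(x),\qquad \|P\|_2\|Q\|_2\le2\sqrt N\,G.$$

*Proof.* Restrict $w$ to the affine hull of the feasible set, and take a relative interior point $w^\circ$. Every $A_i(w)$ vanishes on $\ker A_i(w^\circ)$. After deleting these kernels, the system is strictly feasible.

Let $L_w$ be the image of $w$. Semidefinite duality gives
$$L_w(g_a)=\sum_{i=0}^b\operatorname{tr}P_i(a)A_i(w),\qquad P_i(a)\succeq0,$$
where $A_0=1$ is an extra block of order $R_0=1$. Choose a feasible $w(x)$ mapping to the evaluation at $x$, and put $Q_i(x)=A_i(w(x))$. All choices can be made semialgebraic, hence Borel. The functions $\mu_i(a,x)=\operatorname{tr}P_i(a)Q_i(x)$ are nonnegative, and their sum is at most $G$.

Compress $P_i$ and $Q_i$ to the sum of the ranges of all the $Q_i(x)$. This preserves $\mu_i$. Finitely many $Q_i(x)$ now have a positive definite sum, so $P_i$ is bounded. Repeating this with the roles exchanged makes $Q_i$ bounded too.

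Fix $i$ and $\kappa>0$. For invertible $U$, put
$$X=U(P_i+\kappa I)U^T,\qquad Y=U^{-T}(Q_i+\kappa I)U^{-1}.$$
The quantity $\|X\|_2^2+\|Y\|_2^2$ tends to infinity when $U$ or $U^{-1}$ does, so it has a minimizer. Differentiating there along $e^{tZ}U$, for symmetric $Z$, gives $\mathbb EX^2=\mathbb EY^2=:S$.

Take $a$ and $x$ independent. Then
$$\frac{(\operatorname{tr}S)^2}{R_i}\le\operatorname{tr}S^2=\mathbb E\operatorname{tr}(X^2Y^2)\le\mathbb E\big[\|X\|_F\|Y\|_F\operatorname{tr}(XY)\big]\le\operatorname{tr}S\cdot\|\operatorname{tr}(XY)\|_2 .$$
So $\operatorname{tr}S\le R_i\|\mu_i\|_2+o(1)$ as $\kappa\to0$. The same bound holds for $\|UP_iU^T\|_2^2$ and $\|U^{-T}Q_iU^{-1}\|_2^2$.

Let $P$ and $Q$ be the direct sums of these rescaled blocks. By Cauchy–Schwarz, $\sum_iR_i\|\mu_i\|_2\le\sqrt{N+1}\,G<2\sqrt N\,G$. Taking $\kappa$ small finishes the proof. ∎

### 3.2 The univariate step

Fix $s\ge1$ and put $k=4s+3$. Give the unit ball $\mathbb B$ and the unit sphere $\mathbb S$ of $\mathbb R^k$ their uniform probability measures. For a real symmetric matrix function $Q\in L^2(\mathbb B)$ and $a\in\mathbb S$, define
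$$\widehat Q(\xi)=\mathbb E_x\,Q(x)e^{-i\xi\cdot x},\qquad \lambda(a)=\int_{\mathbb R}(1+|\omega|)^{2s}\|\widehat Q(\omega a)\|_F\,d\omega .$$
Split the integral at $|\omega|=1$. Since $(k-1)/2=2s+1$, Cauchy–Schwarz gives
$$\lambda(a)\le4^s\Big[2\|Q\|_2+\Big(2\int_{\mathbb R}|\omega|^{k-1}\|\widehat Q(\omega a)\|_F^2\,d\omega\Big)^{1/2}\Big].$$
Let $v_k\ge k^{-k/2}$ be the volume of $\mathbb B$. By polar coordinates and Plancherel, the last integral has mean $2(2\pi)^k\|Q\|_2^2/(kv_k^2)$ over $a$. Therefore
$$\|\lambda\|_2\le k^{O(k)}\|Q\|_2. \tag{1}$$
The implied constant is absolute. In particular, it does not depend on the order of the matrix $Q$.

Define the Radon transform by
$$T_tQ(a)=\frac1{2\pi}\int_{\mathbb R}\widehat Q(\omega a)e^{i\omega t}\,d\omega .$$
By (1), $T_t:L^2(\mathbb B)\to L^2(\mathbb S)$ is bounded and depends continuously on $t$ in operator norm.

When $\lambda(a)<\infty$, Fourier inversion shows that $t\mapsto T_tQ(a)$ is a $C^{2s}$ density for the image under $x\mapsto a\cdot x$ of the measure with density $Q$. This has two consequences:

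- if $Q\succeq0$, then $T_tQ(a)\succeq0$ for all real $t$;
- for $\varphi\in C_c(\mathbb R)$, the operator $\int\varphi(t)T_t\,dt$ has kernel $\varphi(a\cdot x)$.

Now fix a nonempty finite set $\Omega\subset[-1,1]$ and $0<\delta\le1$. Let $I$ be the disjoint union of $\{0,\dots,s\}$ and $\Omega$. Define functions on $\Omega$ by
$$\phi_i(u)=(\delta u)^i\quad(0\le i\le s),\qquad \phi_v(u)=\delta^s\,\mathbf 1[u=v]\quad(v\in\Omega).$$

**Lemma 5.** For every $Q\succeq0$ in $L^2(\mathbb B)$ there is a block matrix function $Q'=(Q'_{\alpha\beta})_{\alpha,\beta\in I}\succeq0$ on $\mathbb S$ such that
$$T_{\delta u}Q=\sum_{\alpha,\beta\in I}\phi_\alpha(u)\phi_\beta(u)Q'_{\alpha\beta}\quad(u\in\Omega),\qquad \|Q'\|_2\le|\Omega|\,k^{O(k)}\|Q\|_2 .$$
If $Q$ depends measurably on further parameters, $Q'$ can be chosen jointly measurable.

*Proof.* Fix $a$ with $\lambda=\lambda(a)<\infty$, and write $\sigma(t)=T_tQ(a)$.

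*Step 1: add a correction.* For a real symmetric matrix $X$, write $\operatorname{abs}X=(X^2)^{1/2}$. Put
$$E=\frac1{2\pi(2s)!}\int_{\mathbb R}\omega^{2s}\big(\operatorname{abs}\operatorname{Re}\widehat Q(\omega a)+\operatorname{abs}\operatorname{Im}\widehat Q(\omega a)\big)\,d\omega .$$
Then $-E\preceq\sigma^{(2s)}(t)/(2s)!\preceq E$ for all $t$. Both $\|E\|_F$ and $\|\sigma(t)\|_F$ are at most $\lambda/(2\pi)$. Define
$$\Pi(t)=\sum_{i<2s}\frac{\sigma^{(i)}(0)}{i!}t^i+t^{2s}E .$$
Taylor's theorem, applied to each scalar function $z^T\sigma(t)z$, gives $0\preceq\Pi(t)-\sigma(t)\preceq2t^{2s}E$. Hence $\Pi\succeq0$ on $\mathbb R$, and
$$\|\Pi(t)\|_F\le\lambda,\qquad\|\Pi(t)-\sigma(t)\|_F\le t^{2s}\lambda\qquad(|t|\le1). \tag{2}$$

*Step 2: factor.* By (F3), $\Pi=BB^T$ with $B(t)=\sum_{i=0}^sB_it^i$. We may assume that $B$ has at least as many columns as rows. By (2), $\|B(t)\|_{S_4}\le\sqrt\lambda$ on $[-1,1]$. Repeated use of (F1) gives $\|B_i\|_{S_4}\le s^{2s}\sqrt\lambda$.

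*Step 3: remove the correction on $\Omega$.* We use an inequality of Powers–Størmer type:
$$\|X-Y\|_{S_4}^2\le\|X^2-Y^2\|_F\qquad(X,Y\succeq0). \tag{3}$$
To prove it, let $z$ be a unit eigenvector of $X-Y$ with eigenvalue $\mu$. Then $z^T(X^2-Y^2)z=\mu\,z^T(X+Y)z$, which has absolute value at least $\mu^2$. Squaring and summing over an orthonormal eigenbasis gives (3).

For $v\in\Omega$, write $B(\delta v)=\Pi(\delta v)^{1/2}V_v$, where $V_v$ has orthonormal rows. Put
$$B_v=\delta^{-s}\big(\sigma(\delta v)^{1/2}-\Pi(\delta v)^{1/2}\big)V_v .$$
By (2) and (3), $\|B_v\|_{S_4}^2\le\lambda$. By construction,
$$\sum_{\alpha\in I}\phi_\alpha(u)B_\alpha=\sigma(\delta u)^{1/2}V_u\qquad(u\in\Omega).$$
So $Q'_{\alpha\beta}(a)=B_\alpha B_\beta^T$ is a positive semidefinite block matrix satisfying the required identity. Moreover,
$$\|Q'(a)\|_F=\Big\|\sum_\alpha B_\alpha^TB_\alpha\Big\|_F\le\big((s+1)s^{4s}+|\Omega|\big)\lambda(a). \tag{4}$$
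Together with (1), this gives the norm bound.

Positive semidefiniteness, the identity and the bound (4) are semialgebraic conditions on $Q'(a)$, $\lambda(a)$ and the finitely many matrices $\sigma(\delta v)$. A semialgebraic choice of $Q'(a)$ in terms of these data gives joint measurability. On the null set where $\lambda=\infty$, put $Q'=0$. ∎

### 3.3 The transfer principle

**Proposition 6.** Suppose an $\varepsilon$-sound shadow of size $N$ exists in $n$ variables. Let $s,k,\Omega,\delta$ be as above, and let $mk\le n$. Let $\Phi\ne0$ be a quartic that is nonnegative on $\mathbb R^m$, and put $W=k^2|\Phi|_1\delta^{-4}$. Then there are maps $H_J$ from $\Omega^m$ to a common Euclidean space, indexed by $J\subseteq\{1,\dots,m\}$, with the following properties.

**(a)** With the variables in $J$ fixed, $H_J$ is a polynomial of degree at most $s$ in each remaining variable.

**(b)** $|H_J(u)|^2\le(k|\Omega|)^{O(km)}\sqrt N\,W\,\delta^{2s|J|}$, with an absolute implied constant.

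**(c)** The sum $H=\sum_JH_J$ satisfies $\big||H(u)|^2-\Phi(u)\big|\le\varepsilon W+n\delta^2|\Phi|_1$.

*Proof.* View $\mathbb B^m$ as a subset of $[-1,1]^n$, setting unused coordinates to zero. For $a\in\mathbb S^m$, define
$$f_a(x_1,\dots,x_m)=\Phi(a_1\cdot x_1/\delta,\dots,a_m\cdot x_m/\delta).$$
This is a nonnegative quartic with $|f_a|_1\le W$. By soundness, Lemma 4 applies to $g_a=f_a+\varepsilon W$ with $G=2W$. It gives $P,Q$ with $\|P\|_2\|Q\|_2\le4\sqrt N\,W$.

For $t\in\mathbb R^m$, let $T_t=T_{t_1}\otimes\dots\otimes T_{t_m}$. For every $a$, the vector $(a_j\cdot x_j)_j$ has density
$$\rho(t)=\gamma^m\prod_j(1-t_j^2)_+^{2s+1},\qquad\gamma=v_{k-1}/v_k\ge\tfrac12 .$$
We claim that, for all $t$,
$$\mathbb E_a\operatorname{tr}\big(P(a)\,T_tQ(a)\big)=\rho(t)\big(\Phi(t/\delta)+\varepsilon W\big). \tag{5}$$
Indeed, both sides are continuous in $t$. Against a product test function $\prod_j\varphi_j(t_j)$, both integrate to $\mathbb E_{a,x}\,g_a(x)\prod_j\varphi_j(a_j\cdot x_j)$.

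Apply Lemma 5 to $Q$ in the variable $x_1$, treating the other variables as parameters. This gives a positive semidefinite block matrix $Q^{(1)}(a_1,x_2,\dots,x_m)$. Apply the lemma to the whole matrix $Q^{(1)}$ in the variable $x_2$, and continue. The operators $T_{t_j}$ act entrywise, so they commute with taking linear combinations of blocks. After $m$ steps we have $Q^{(m)}\succeq0$ on $\mathbb S^m$ with
$$T_{\delta u}Q=\sum_{\alpha,\beta\in I^m}\phi_\alpha(u)\phi_\beta(u)Q^{(m)}_{\alpha\beta},\qquad\|Q^{(m)}\|_2\le|\Omega|^mk^{O(km)}\|Q\|_2 ,$$
where $u\in\Omega^m$ and $\phi_\alpha(u)=\prod_j\phi_{\alpha_j}(u_j)$.

The scalar matrix with entries $\gamma^{-m}\,\mathbb E_a\operatorname{tr}(PQ^{(m)}_{\alpha\beta})$ is positive semidefinite. It is therefore the Gram matrix of vectors $h_\alpha$, and $|h_\alpha|^2\le2^m\|P\|_2\|Q^{(m)}\|_2$.

Let $H_J(u)$ be the sum of $\phi_\alpha(u)h_\alpha$ over those $\alpha$ whose entries from the $\Omega$-part of $I$ occupy exactly the positions in $J$. Then (a) is immediate. For these $\alpha$ we have $|\phi_\alpha|\le\delta^{s|J|}$, which gives (b). Finally, (5) gives
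$$|H(u)|^2=(\Phi(u)+\varepsilon W)\prod_j(1-\delta^2u_j^2)^{2s+1}.$$
The product lies in $[0,1]$ and is at least $1-n\delta^2$. This proves (c). ∎

## 4. The Chebyshev instance: proof of Theorem 2

We first make (F4) robust. Let $\mathcal G_r=\{j/(8r^2):0\le j\le8r^2\}$.

**Lemma 7.** If $r\ge2$ and $q\in\mathcal M_r$, then $\max_{t\in\mathcal G_r}|q(t)-t|>1/(1040\,r^6)$.

*Proof.* Put $e=q-t$ and $\mu=\max_{[0,1]}|e|$. By (F1), $|e'|\le8r^2\mu$ and $|e''|\le64r^4\mu$ on $[0,1]$. The first bound gives $\max_{\mathcal G_r}|e|\ge\mu/2$. So it suffices to rule out $\mu\le1/(520r^6)$.

Write $e=e(0)+e'(0)t+t^2\tilde e$. Then $|\tilde e|\le b:=32r^4\mu$ on $[0,1]$. Applying (F2) to $b-\tilde e$ shows that $t^2(b-\tilde e)\in\mathcal M_r$. Also
$$2-t^2=(t^2-t/2-1)^2+(1-t/2)^2+t^2/2+t^3(1-t)\in\mathcal M_r .$$
Hence
$$q+t^2(b-\tilde e)+b(2-t^2)=(1+e'(0))\,t+e(0)+2b\in\mathcal M_r .$$
If $\mu\le1/(520r^6)$, then $1+e'(0)\ge\frac12$ and $e(0)+2b\le65r^4\mu\le1/(8r^2)$. So $t+c\in\mathcal M_r$ for some $c\le1/(4r^2)$, contradicting (F4). ∎

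*Proof of Theorem 2.* All implied constants in this proof are absolute. Take
$$m=3,\qquad s=\lfloor(n-9)/12\rfloor\ge3,\qquad r=5s,\qquad\eta=10^{-4}r^{-6}.$$
Then $3k\le n$. Define
$$\Phi(u)=u_1+\eta+4\eta^{-5}\big[(u_3-u_1^2)^2+(u_2^2-u_1u_3+u_3^2)^2\big].$$

This quartic is nonnegative on $\mathbb R^3$. Only the case $u_1=-b<-\eta$ needs checking. If $u_3\le b^2/2$, the first square is at least $b^4/4$. Otherwise the second square is at least $b^6/4$. In both cases the bracket is at least $b\eta^5/4$.

On the two branches $z_\pm(t)=\big(t,\pm\sqrt{t^3(1-t)},t^2\big)$, $0\le t\le1$, we have $\Phi=t+\eta$. Let $\Omega$ consist of all coordinates of the points $z_\pm(t)$ with $t\in\mathcal G_r$. Both $|\Omega|$ and $|\Phi|_1$ are at most $n^{O(1)}$.

Choose $\delta$ so that $\varepsilon W=\eta$. Then $\delta^4\le n^{O(1)}\varepsilon$. The claimed bound is trivial unless $\varepsilon\le n^{-A}$. For large $A$ we may therefore assume that $\delta\le1$ and $n\delta^2|\Phi|_1\le\eta$. Proposition 6(c) gives
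$$\big||H(z_\pm(t))|^2-t\big|\le3\eta\qquad(t\in\mathcal G_r). \tag{6}$$

By (a), $H_\emptyset$ is a polynomial map of degree at most $s$ in each variable. Hence
$$H_\emptyset(z_\pm(t))=U(t)\pm\sqrt{t^3(1-t)}\,V(t)$$
for polynomial maps $U,V$ with $\deg U\le r$ and $\deg V\le r-2$. The average of $|H_\emptyset|^2$ over the two branches is
$$q=|U|^2+t^3(1-t)|V|^2\in\mathcal M_r .$$

If $|H-H_\emptyset|\le\eta$ on $\Omega^3$, then (6) gives $|q(t)-t|\le6\eta$ on $\mathcal G_r$, contradicting Lemma 7. So some $H_J$ with $J\ne\emptyset$ has norm greater than $\eta/7$ at some point. By (b),
$$1\le n^{O(n)}\sqrt N\,\delta^{2s-4}.$$
Since $n=O(s-2)$, this gives $N\ge(n^{O(1)}\varepsilon)^{-(s-2)}$. As $s-2=\lfloor(n-33)/12\rfloor$, the lower bound follows.

For the upper bound, note that each coefficient of a quartic $f$ is determined by a restriction of $f$ to four coordinates. So $|f|_1=O(n^4)\|f\|$. Take the convex hull of the evaluations on a grid of mesh $h$. Add to it the box of functionals $e$ with $e(1)=0$ and $|e(x^\alpha)|\le4h$. The result is an $O(n^4h)$-relaxation of size $O(1/h)^n+O(n^4)$. For $\varepsilon\le n^{-2A}$, this gives $N_{n,4}(\varepsilon)\le\varepsilon^{-O(n)}$. ∎

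## 5. The lower bound in Theorem 1

Section 4 discarded every $H_J$ with $J\ne\emptyset$, which loses a factor of three in the exponent. We now take $m$ large and discard only the terms with $|J|\ge m-15$. This requires a quartic that is not a sum of squares even of certain non-polynomial functions.

### 5.1 A rigid quartic

Identify $\mathbb R^{16}$ with the $2\times2$ quaternionic matrices $\tau=(\tau_{ij})$. Consider the classical quaternionic Cauchy–Schwarz form
$$M(\tau)=(|\tau_{11}|^2+|\tau_{21}|^2)(|\tau_{12}|^2+|\tau_{22}|^2)-|\bar\tau_{11}\tau_{12}+\bar\tau_{21}\tau_{22}|^2 .$$
It is a nonzero, nonnegative, homogeneous quartic. It vanishes on the image of the map $\psi(p,q)=(p_iq_j)_{i,j}$, where $p,q\in\mathbb H^2$. This map is polynomial with integer coefficients.

**Lemma 8.** If $g$ is a complex polynomial of degree at most two and $g\circ\psi=0$, then $g=0$.

*Proof.* The identity persists after complexification, and $\mathbb H\otimes\mathbb C\cong\mathbb C^{2\times2}$. The complexified map $\psi$ multiplies a $4\times2$ matrix by a $2\times4$ matrix. So $g$ vanishes on all complex $4\times4$ matrices of rank at most two. These include all matrices with at most two nonzero entries. Every monomial of $g$ involves at most two entries, so $g=0$. ∎

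Fix $s\ge1$ and $m\ge16$. Let $C$ be a rational $16\times m$ matrix in which any 16 of the columns $c_1,\dots,c_m$ are independent, such as a Vandermonde matrix. Put
$$\Phi(u)=M(Cu).$$

Call a function $h$ on $\mathbb Q^m$ *tame* if it satisfies the following relations. For any $m-15$ of the variables, taking $s+1$ finite differences in each of them, with arbitrary rational steps, gives zero. These are countably many linear relations, each involving finitely many values of $h$. The family of relations is invariant under rational translations and dilations.

**Proposition 9.** There is no positive semidefinite kernel $K$ on $\mathbb Q^m$ such that $K(u,u)=\Phi(u)$ for all $u$ and every function $K(\cdot,u')$ is tame.

*Proof.* Suppose such a kernel exists.

*Step 1: reduce to one scalar function.* These kernels form a convex set. The set is compact under pointwise convergence, since $|K(u,u')|^2\le\Phi(u)\Phi(u')$. The abelian group $\Lambda=\ker C\subseteq\mathbb Q^m$ acts on it by simultaneous translation of both arguments. By the Markov–Kakutani theorem, we may take $K$ to be invariant.

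Write $K(u,u')=\langle F(u),F(u')\rangle$, where the vectors $F(u)$ span a dense subspace of a separable complex Hilbert space. Then $F$ is tame, and the maps $F(u)\mapsto F(u+v)$ define a unitary representation of the countable group $\Lambda$. By the spectral theorem, we may take the space to be some $L^2(Y,\nu)$ on which $\Lambda$ acts by multiplication operators.

For almost every $y\in Y$, the function $h(u)=F(u)(y)$ has these properties:

1. $h$ is tame.
2. $h(u+v)=\chi(v)h(u)$ for all $v\in\Lambda$, where $\chi$ is a unitary character of $\Lambda$.
3. $h(u)=0$ whenever $\Phi(u)=0$.
4. $\liminf_{L\to\infty}L^{-5}\sum_{\ell=1}^L|h(\ell u)|^2<\infty$ for every $u$.

Each property consists of countably many conditions that hold almost everywhere. Property 4 follows from Fatou's lemma, because $\int|F(\ell u)|^2d\nu=\ell^4\Phi(u)$. Since $\Phi\ne0$, we can fix such a $y$ with $h\ne0$.

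Extend $\chi$ to $\mathbb Q^m$ using a linear projection onto $\Lambda$. By property 2,
$$h(u)=\chi(u)\,g(Cu)$$
for a nonzero function $g:\mathbb Q^{16}\to\mathbb C$.

*Step 2: $g$ is an exponential polynomial.* The complex group algebra of $\mathbb Q^{16}$ acts on functions through the shifts $S_\tau$. Let $\mathfrak a_j$ be the ideal generated by the elements $\chi(be_j)S_{bc_j}-1$ with $b\in\mathbb Q$. Tameness says that $\prod_{j\in J}\mathfrak a_j^{s+1}$ annihilates $g$ whenever $|J|\ge m-15$.

If $|Z|=16$, the columns $c_j$ with $j\in Z$ form a basis of $\mathbb Q^{16}$. So there is a unique unitary character $w_Z$ of $\mathbb Q^{16}$ with $w_Z(bc_j)=\overline{\chi(be_j)}$ for all $j\in Z$ and $b\in\mathbb Q$. The ideal $\mathfrak m_Z=\sum_{j\in Z}\mathfrak a_j$ is the maximal ideal generated by all $S_\tau-w_Z(\tau)$.

By the pigeonhole principle, $\mathfrak m_Z^{16s+1}\subseteq\sum_{j\in Z}\mathfrak a_j^{s+1}$. A set that meets every 16-element subset of $\{1,\dots,m\}$ has at least $m-15$ elements. Expanding the product therefore shows that $\prod_{|Z|=16}\mathfrak m_Z^{16s+1}$ annihilates $g$.

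The Chinese remainder theorem now gives a finite sum
$$g(\tau)=\sum_w p_w(\tau)\,w(\tau)$$
over distinct unitary characters $w$, where each $p_w$ is annihilated by all finite differences of some fixed order. Newton's interpolation formula on the nested lattices $\frac1{q!}\mathbb Z^{16}$ shows that each $p_w$ is a polynomial.

*Step 3: every $p_w$ vanishes.* We use an elementary fact. Let $\zeta_i$ be distinct complex numbers of modulus one. Let $\pi_i$ be univariate polynomials, not all zero, of maximum degree $e$. Then
$$L^{-2e-1}\sum_{\ell=1}^L\Big|\sum_i\pi_i(\ell)\zeta_i^\ell\Big|^2\quad\text{has a positive limit.} \tag{7}$$
Indeed, the diagonal terms give a positive limit, and each cross term sums to $O(L^{2e})$ by summation by parts.

For $w\ne w'$, the vectors $\tau$ such that $w=w'$ on $\mathbb Q\tau$ form a proper subspace of $\mathbb Q^{16}$. Let $\theta$ be a product of nonzero linear forms that vanishes on all these finitely many subspaces.

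Suppose $\theta(\tau)\ne0$. For large $q$, the numbers $w(\tau/q!)$ are distinct. Apply (7) to $g(\ell\tau/q!)$. Property 4 shows that each polynomial $\ell\mapsto p_w(\ell\tau)$ has degree at most two. If also $M(\tau)=0$, property 3 shows that each of them is zero.

The first conclusion holds on a Zariski dense set of $\tau$, so $\deg p_w\le2$. The second shows that $(\theta p_w)\circ\psi$ vanishes at all rational points, hence identically. Lemma 8, applied to each linear factor, gives $\theta\circ\psi\ne0$. So $p_w\circ\psi=0$, and Lemma 8 gives $p_w=0$. This contradicts $g\ne0$. ∎

### 5.2 Completing the proof

Take
$$s=\lceil\sqrt n/8\rceil,\qquad m=\lfloor n/(4s+3)\rfloor,\qquad\beta=s(m-15)-2 .$$
Then
$$\beta\ge\frac n4-\frac{3n}{16s}-16s-2\ge\frac n4-4\sqrt n-18 .$$
It suffices to show that $N\ge c\,\varepsilon^{-\beta}$. We may assume $\beta>0$, so that $m\ge16$.

Suppose instead that there is a sequence of $\varepsilon$-sound shadows with $N\varepsilon^\beta\to0$. Define $\delta$ by $\delta^4=\varepsilon\,(N\varepsilon^\beta)^{-1/(2\beta)}$. Along the sequence,
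$$\varepsilon\delta^{-4}\to0,\qquad N\delta^{4\beta}\to0,\qquad\delta\to0 .$$

Fix a finite set $\Omega\subset\mathbb Q\cap[-1,1]$, and apply Proposition 6 to $\Phi(u)=M(Cu)$. For $|J|\ge m-15$, part (b) gives $|H_J|^2=O(\sqrt N\,\delta^{2\beta})\to0$. By (c), the map
$$\widetilde H=\sum_{|J|\le m-16}H_J$$
satisfies $|\widetilde H|^2\to\Phi$ on $\Omega^m$.

If $|J|\le m-16$, then any $m-15$ variables include one outside $J$. So by (a), $\widetilde H$ satisfies every tameness relation whose points all lie in $\Omega^m$. Take a subsequential limit of the Gram kernels $\langle\widetilde H(u),\widetilde H(u')\rangle$. This is a positive semidefinite kernel on $\Omega^m$ with diagonal $\Phi$ that satisfies those relations.

Since $\Phi$ is homogeneous, rescaling gives such a kernel for every finite $\Omega\subset\mathbb Q$. Exhaust $\mathbb Q$ by finite sets and take a diagonal subsequence. The limit is a kernel on $\mathbb Q^m$ of the kind excluded by Proposition 9. This contradiction proves the lower bound. ∎

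## 6. The upper bound in Theorem 1

We use one moment matrix of constant order on each cell of a grid. The next lemma shows that the error is of fourth order in the mesh. It is a moment-side relative of the Fefferman–Phong inequality [FP]; see [ZC] for related results on quartic regularization.

**Lemma 10.** Let $h>0$, and let $L$ be a functional on $\mathbb R[y_1,\dots,y_n]_{\le4}$ that is nonnegative on squares, with $L(1)=1$ and $L(|y|^4)\le h^4$. Then there is a random vector $Y$ with $\mathbb E\,p(Y)=L(p)$ whenever $\deg p\le3$, and with $\mathbb E|Y|^4=O_n(h^4)$.

*Proof.* Scale so that $h=1$. By Cauchy–Schwarz, $L(|y|^2)\le1$, and the mean $b=L(y)$ satisfies $|b|\le1$. The triangle inequality for the seminorm $L(q^2)^{1/2}$ gives $L(|y-b|^4)\le16$.

After a translation and a rotation, we may therefore assume that
$$L(y)=0,\qquad L(yy^T)=\Sigma=\operatorname{diag}(\lambda_i^2),\qquad0\le\lambda_i\le1,\qquad L(|y|^4)\le16 .$$
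Cauchy–Schwarz gives $|L(y_iy_jy_l)|\le4\min(\lambda_i,\lambda_j,\lambda_l)$.

Apply the identity
$$24z_iz_jz_l=\sum_{\sigma,\sigma'=\pm1}\sigma\sigma'(z_i+\sigma z_j+\sigma'z_l)^3$$
to each term of $L((z\cdot y)^3)$. This gives
$$L((z\cdot y)^3)=\sum_\nu c_\nu(v_\nu\cdot z)^3$$
with at most $4n^3$ terms. They satisfy $0<|c_\nu|\le1$, $|v_\nu|\le3$ and $c_\nu^2v_\nu v_\nu^T\preceq\Sigma$.

For any $\mu_2>0$ and any $\mu_3$, there is a centered random variable with these second and third moments, supported on the two roots of $\xi^2=(\mu_3/\mu_2)\xi+\mu_2$. Its fourth moment is $\mu_3^2/\mu_2+\mu_2^2$. Take independent such variables $\xi_\nu$ with $\mu_2=c_\nu^2/(4n^3)$ and $\mu_3=c_\nu$. Their fourth moments are at most $4n^3+1$.

The vector $\sum_\nu\xi_\nu v_\nu$ has the required third moments, and its covariance is at most $\Sigma$. Add an independent centered Gaussian vector with the missing covariance. The resulting vector $Y$ has all the required properties. ∎

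For $f$ of degree at most $d$, put $\tilde f(\theta)=f(\cos\theta_1,\dots,\cos\theta_n)$. Let $f_\theta(y)$ be the cubic Taylor polynomial of $y\mapsto\tilde f(\theta+y)$ at $0$. There is $C_1=C_1(n,d)$ such that
$$|\tilde f(\theta+y)-f_\theta(y)|\le C_1\|f\|\,|y|^4\qquad\text{for all }\theta,y\in\mathbb R^n. \tag{8}$$

Let $\Theta$ be an $h$-net of $[0,\pi]^n$ with $O_n(h^{-n})$ points. Let $\mathcal C$ consist of the functionals
$$L(f)=\sum_{\theta\in\Theta}L_\theta(f_\theta)+e(f)$$
subject to the following conditions:

- each $L_\theta$ is a functional on quartics that is nonnegative on squares;
- $L_\theta(|y|^4)\le h^4L_\theta(1)$ for each $\theta$, and $\sum_\theta L_\theta(1)=1$;
- $e(1)=0$ and $|e(x^\alpha)|\le C_1h^4$ for all $|\alpha|\le d$.

This is a shadow of size $O_{n,d}(h^{-n})$.

It contains every evaluation on the cube. Indeed, write a point as $\cos(\theta+y)$ with $\theta\in\Theta$ and $|y|\le h$. Take $L_\theta$ to be the evaluation at $y$, and all other $L_{\theta'}$ to be zero. By (8), the remainder is an admissible $e$.

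Now take any $L\in\mathcal C$. If $L_\theta(1)=0$, the moment matrix of $L_\theta$ has zero diagonal, so $L_\theta=0$. Otherwise Lemma 10 and (8) give
$$\frac{L_\theta(f_\theta)}{L_\theta(1)}=\mathbb E f_\theta(Y)\ge\min_{[-1,1]^n}f-O_{n,d}(h^4)\|f\| .$$
Also $|e(f)|=O_{n,d}(h^4)\|f\|$. Taking $h$ to be a small multiple of $\varepsilon^{1/4}$ completes the proof of Theorem 1. ∎

## 7. Separable states: proof of Theorem 3

*Lower bound.* Put $n=D-1$, and let $\mathcal K$ be a shadow of size $N$ as in the theorem. We build a sound shadow from it.

For a quartic $f$ in $n$ variables, let $F_f$ be the fully symmetric tensor of its degree-four homogenization, viewed as an operator on $\mathbb C^D\otimes\mathbb C^D$. Then $\|F_f\|_F\le|f|_1$. For real $v$, the number $\operatorname{tr}F_f(vv^T\otimes vv^T)$ is the value of the homogenization at $v$.

Define
$$Z=2\,\mathrm{Id}-\mathrm{SWAP}-\sum_{i,j}(e_i\otimes e_i)(e_j\otimes e_j)^T .$$
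Its operator norm is at most $D+3$. For rank-one orthogonal projectors $X$ and $Y$,
$$\Delta:=\operatorname{tr}Z(X\otimes Y)=\tfrac12\big(\|X-Y\|_F^2+\|\bar X-Y\|_F^2\big).$$
Hence $\|X-Y\|_F\le\sqrt{2\Delta}$ and $\|X-\operatorname{Re}X\|_F\le\sqrt\Delta$.

Let $v$ be a real unit eigenvector for the largest eigenvalue of $\operatorname{Re}X$. Then $V=vv^T$ is a rank-one projector nearest to $\operatorname{Re}X$. So $\|X-V\|_F\le2\sqrt\Delta$, and therefore $\|X\otimes Y-V\otimes V\|_F\le6\sqrt\Delta$. By concavity of the square root, every nonnegative quartic $f$ satisfies
$$\operatorname{tr}F_f\rho'\ge-6|f|_1\sqrt{\operatorname{tr}Z\rho'}\qquad(\rho'\in\mathrm{Sep}_D). \tag{9}$$

Let $\mathcal C$ consist of the functionals $L(f)=\theta\operatorname{tr}F_f\rho$ with
$$\rho\in\mathcal K,\qquad\operatorname{tr}Z\rho=0,\qquad1\le\theta\le D^2,\qquad L(1)=1 .$$
If $w$ denotes the variables describing $\mathcal K$, then in the variables $(\theta w,\theta)$ the set $\mathcal C$ is a shadow of size $N+2$. It contains the evaluation at each $x\in[-1,1]^n$: take $\rho=vv^T\otimes vv^T$ with $v=(1,x)/\sqrt{1+|x|^2}$, and $\theta=(1+|x|^2)^2$.

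Every admissible $\rho$ is within $\varepsilon$ of some $\rho'\in\mathrm{Sep}_D$, and then $\operatorname{tr}Z\rho'\le(D+3)\varepsilon$. By (9), $\mathcal C$ is $\varepsilon'$-sound with
$$\varepsilon'=D^2\big(\varepsilon+6\sqrt{(D+3)\varepsilon}\big).$$
If $A'$ is large enough and $\varepsilon\le D^{-A'}$, then $n^A\varepsilon'\le\varepsilon^{1/3}$. The bound proved in Section 4 gives $N+2\ge\varepsilon^{-\lfloor(D-34)/12\rfloor/3}$. Hence $N\ge\varepsilon^{-\Omega(D)}$.

*Upper bound.* Take an $(\varepsilon/4)$-net $\{x_i\}$ of the unit sphere of $\mathbb C^D$ with at most $(12/\varepsilon)^{2D}$ points. The set
$$\Big\{\sum_ix_ix_i^*\otimes Y_i:\ Y_i\succeq0,\ \sum_i\operatorname{tr}Y_i=1\Big\}$$
lies in $\mathrm{Sep}_D$ and comes within $\varepsilon/2$ of every separable state. Add the trace-norm ball of radius $\varepsilon/2$, which is a shadow of size $D^{O(1)}$. The result is an admissible shadow of size $\varepsilon^{-O(D)}$. ∎

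## 8. What remains open

Theorem 1 determines the exponent up to an additive $O(\sqrt n)$ when size counts matrix entries. If size is instead the total matrix order $\sum_iR_i$, our results place the exponent between $n/8-O(\sqrt n)$ and $n/4$. We have also not determined the smallest number of variables in which polylogarithmic approximation fails. Theorem 2 shows that it is at most 45.
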